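\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\h}{\hbar}
\newcommand{\src}{\mathbf s}
\newcommand{\tgt}{\mathbf t}
\newcommand{\reg}{\mathrm{reg}}

\begin{document}

\title{Integration and operator quantization of Poisson manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an integrable Poisson manifold can be quantized by bounded operators to second order in $\h$, with $\h$ ranging over $(0,1]$ or over the numbers $1/k$, only if its symplectic groupoid is prequantizable. We prove the converse, to all orders and with no polarization, for regular Poisson manifolds, log symplectic manifolds, and all other $E$-symplectic manifolds. For an arbitrary integrable Poisson manifold, the converse holds on the dense open set of regular points. We also give a closed, non-integrable Poisson manifold on which no star product is realized by operators along any sequence $\h\to0$.
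\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Lie's third theorem is also a quantization theorem. If $G$ integrates the Lie algebra $\mathfrak g$, then convolution on $G$ turns functions on the Poisson manifold $\mathfrak g^*$ into operators. The product of two such operators has an expansion in $\h$ that begins with the pointwise product and the Poisson bracket.

Karasev, Weinstein and Zakrzewski introduced symplectic groupoids in order to do the same for any Poisson manifold $M$ (see \cite{KM,We,Za}). Their plan was to integrate $M$ to a symplectic groupoid $\Sigma(M)$, prequantize $\Sigma(M)$, choose a polarization, and form a convolution algebra. The classical half of this plan is well understood. Crainic and Fernandes \cite{CF1,CF2} determined when $\Sigma(M)$ is smooth. Cattaneo, Dherin and Weinstein \cite{CDW} proved that $\Sigma$ is an equivalence of categories, taking complete Poisson maps to symplectic comorphisms. Prequantizability of $\Sigma(M)$ is a condition on periods \cite{WX,Cr,CZ}.

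We study here the question behind the plan: \emph{does $\Sigma(M)$ decide whether $M$ can be quantized by operators?} The answer depends on the accuracy one asks for. Formal star products always exist \cite{Ko}. The axioms of strict quantization concern only leading terms, and without the reality condition they can be met even by brackets that violate the Jacobi identity \cite{Li}. We therefore ask for one more term, in the spirit of Hawkins \cite{Ha2}, or for a full expansion given by a star product, as in \cite{La}.

Operator quantizations are known for closed integral symplectic manifolds \cite{BG,BMS,Fe,MM,Ch} and for integral ones of bounded geometry \cite{Kor}. Natsume, Nest and Peter \cite{NNP} treated closed symplectic manifolds with $\pi_2=0$ and exact fundamental group. Beyond the symplectic case there are constructions for actions of $\R^d$ \cite{Ri}, for duals of integrable Lie algebroids \cite{LR}, and for examples whose groupoid carries a suitable polarization \cite{Ha1}. Less is known about necessary conditions. Fedosov \cite{Fe} derived integrality conditions from the index theorem, for closed symplectic manifolds and under a hypothesis on traces. Hawkins \cite{Ha2} showed, with no such hypothesis, that the two-sphere has no second order strict deformation quantization over an interval. Ioos, Kazhdan and Polterovich \cite{IKP} proved rigidity results for the sphere and the torus.

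Our main result (Theorem \ref{thm:main}) has two halves. Let $\h$ range over $(0,1]$ or over the numbers $1/k$. First, \emph{if an integrable Poisson manifold has a second order quantization, then its symplectic groupoid is prequantizable at each of these values of $\h$.} This uses no compactness, regularity, trace, or continuity in $\h$. Second, \emph{if the groupoid is prequantizable and the manifold is regular, log symplectic or, more generally, $E$-symplectic, then there is a quantization to all orders.} No polarization is needed. For a general integrable $M$, prequantizability of $\Sigma(M)$ is equivalent to quantizability of the regular part of $M$. In particular, a symplectic manifold can be quantized over an interval exactly when its form vanishes on $\pi_2$.

The failure of Lie's third theorem is also visible to operators. We construct a closed, non-integrable Poisson $5$-manifold with no second order quantization along \emph{any} sequence $\h\to0$ (Theorem \ref{thm:example}). Neither Kontsevich's star product on it nor any other is the expansion of an operator quantization.

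The negative results rest on a lifting property (Proposition \ref{prop:lift}): a sphere in a leaf lifts to a homotopy of hamiltonian flows, and then to an almost flat unitary connection. That quantization approximately represents homotopy classes of hamiltonian paths is an idea we take from Charles and Polterovich \cite{CP}. For the positive result, we show that integrability and prequantizability together make the Bohr--Sommerfeld leaves asymptotically dense. We then quantize all these leaves at once, by carrying the Gaussian kernel calculus of \cite{BG,MM,Ch} over to a Lie groupoid. The use of universal covers goes back to \cite{NNP}.

Two things are not proved here. We do not know whether the converse extends across the singularities of an arbitrary Poisson structure, and we do not claim that our operators depend continuously on $\h>0$.

\section{Quantizations and periods}

Manifolds are Hausdorff and second countable, with the usual exception for arrow spaces of groupoids. Our signs are such that $\{q,p\}=1$ for $\omega=dq\wedge dp$, and the hamiltonian vector field of $F$ is $\{\cdot,F\}$.

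\subsection{Quantizations}

Let $M$ be a Poisson manifold, and let $\Lambda\subset(0,\infty)$ accumulate at $0$. We call $\Lambda$ \textbf{divisible} if $\h/k\in\Lambda$ for all $\h\in\Lambda$ and all integers $k\ge1$. The main examples are $(0,1]$ and $\{1/k\}$. All estimates are in norm, for $\h\to0$ in $\Lambda$.

Consider Hilbert spaces $\mathcal H_\h$ and continuous linear maps $Q=Q_\h:C_c^\infty(M,\C)\to B(\mathcal H_\h)$, for $\h\in\Lambda$, such that
\begin{equation}\label{eq:norm}
Q(\bar f)=Q(f)^*,\qquad \|Q(f)\|\longrightarrow\sup|f|.
\end{equation}
They form a \textbf{second order quantization} over $\Lambda$ if there are bidifferential operators $C$ and $D$ such that, for all $f$ and $g$,
\begin{align}
Q(f)Q(g)&=Q\big(fg+\h C(f,g)\big)+o(\h),\label{eq:prod}\\
[Q(f),Q(g)]&=i\h\,Q\big(\{f,g\}+\h D(f,g)\big)+o(\h^2).\label{eq:comm}
\end{align}
They form a \textbf{full quantization} if there is a bidifferential star product $\sum\h^jC_j$, with $C_1(f,g)-C_1(g,f)=i\{f,g\}$, such that, for all $f$, $g$ and $N$,
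\begin{equation}\label{eq:full}
Q(f)Q(g)=\sum_{j<N}\h^jQ\big(C_j(f,g)\big)+O(\h^N).
\end{equation}

A full quantization is of second order, and both notions restrict to open subsets. By \eqref{eq:norm}, $D$ is real on real functions. The Banach--Steinhaus theorem, applied along sequences in $\Lambda$, shows that the maps $Q$ and the remainders in \eqref{eq:prod} and \eqref{eq:comm}, divided by $\h$ and $\h^2$, are equicontinuous on functions with a fixed compact support. Hence these estimates are uniform when $f$ and $g$ range over compact subsets of $C_c^\infty(M,\C)$. We use this without further comment.

\subsection{Periods and monodromy}

A point $x\in M$ is \textbf{regular} if the rank of the Poisson structure is constant near $x$. The regular points form a dense open union of leaves $M_\reg$. An \textbf{adapted chart} at a regular point $x$ has coordinates $z=q+ip\in\C^n$ and $y\in\R^d$ centred at $x$, with $(q,p)$ canonical and $y$ Casimir.

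A \textbf{sphere family} at $x$ is a smooth family of maps $\sigma_y:[0,1]^2\to M$, for $y$ near $0$, such that $\sigma_y$ takes values in the leaf through $(0,y)$ and sends the boundary to that point. Its \textbf{area} is $a(y)=\int\sigma_y^*\omega$, where $\omega$ is the leafwise symplectic form. Spheres have no holonomy, so each based sphere in the leaf of $x$ belongs to such a family. The covectors $da(0)$ form the \textbf{monodromy group} $N_x$.

Suppose that $M$ is integrable. Let $(\Sigma(M),\Omega)$ be its source $1$-connected symplectic groupoid, with source $\src$ and target $\tgt$. We need two results of Crainic and Fernandes \cite{CF1,CF2}.
\begin{itemize}
\item[(M1)] Some neighborhood of the zero section of $T^*M$ contains no nonzero element of any $N_x$.
\item[(M2)] On a source fibre, $\Omega=\pm\tgt^*\omega$. For $x$ regular, a class in $\pi_2$ of the leaf of $x$ comes from $\pi_2(\src^{-1}(x))$ if and only if $da(0)=0$.
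\end{itemize}
A \textbf{period} of $M$ at $x$ is the integral of $\Omega$ over a $2$-sphere in $\src^{-1}(x)$. We call $\Sigma(M)$ \textbf{prequantizable at} $\h$ if all periods lie in $2\pi\h\Z$. By \cite{Cr,CZ}, this is the condition for the existence of the prequantum central extension of \cite{WX}.

\begin{lem}\label{lem:persist}
A period at $x_0$ is a period at all nearby points. Up to sign, it is the constant area of a sphere family at a regular point.
\end{lem}

\begin{proof}
Represent the sphere by $\gamma:[0,1]^2\to\src^{-1}(x_0)$, sending the boundary to the unit. Choose a smooth, compactly supported family $\alpha(r,s)$ of sections of $T^*M$, zero for $s=0,1$, whose right-invariant vector fields equal $\partial_r\gamma$ at $\gamma(r,s)$. Flowing in $r$ from the unit at $x$ gives squares $\gamma_x$ in $\src^{-1}(x)$ with $\gamma_{x_0}=\gamma$. Three sides of $\gamma_x$ are constant. For $x$ near $x_0$ the fourth is a small loop, which we contract linearly in a submersion chart for $\src$. We obtain based spheres depending smoothly on $x$, and they have equal areas because $\Omega$ is closed. Now take $x$ regular and apply $\tgt$.
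\end{proof}

\subsection{Symplectic Lie algebroids}

A \textbf{symplectic Lie algebroid} \cite{NT} is a Lie algebroid $E\to M$ with a nondegenerate closed form $\omega\in\Gamma(\wedge^2E^*)$. The anchor sends the inverse of $\omega$ to a Poisson structure on $M$. A Poisson manifold is \textbf{$E$-symplectic} if it arises in this way from an algebroid whose anchor is injective over a dense open set (compare \cite{MS}). By a theorem of Debord \cite{De} (see also \cite{CF1}), every Lie algebroid with such an anchor is integrable.

\begin{example}
A regular Poisson manifold is $E$-symplectic, with $E$ the tangent bundle of its foliation. So is a log symplectic manifold, where the sections of $E$ are the vector fields tangent to the degeneracy hypersurface. The $b^m$-symplectic and elliptic symplectic manifolds are further examples.
\end{example}

\section{An example}\label{sec:example}

We now build a Poisson manifold whose holonomy contracts a direction in which the areas of spheres vary.

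Fix an irrational $\lambda\in(0,1)$. Let $\phi$ be a diffeomorphism of the circle with $\phi(y)=\lambda y$ in a coordinate near a fixed point. Give $\R^4\times S^1$ the Poisson structure whose leaves $\R^4\times\{y\}$ carry the standard form. Let $M_0$ be its quotient by the identifications
\[
(w+e_1,y)\sim(w,\phi(y)),\qquad (w+e_j,y)\sim(w,y)\quad(j=2,3,4).
\]
Let $B\subset\R^4=\C^2$ be the ball of radius $1/4$ about $0$. Choose a smooth function $b:S^1\to(0,1/100)$ with $b(y)=b(0)+y/(1-\lambda)$ near $y=0$. We replace $B\times S^1\subset M_0$ by its leafwise symplectic blow-up
\[
\big\{(w,w',y)\in B\times\C\times S^1:\ \pi|w|^2-\pi|w'|^2=b(y)\big\}\big/U(1),
\]
where $U(1)$ acts with weights $1$ on $w$ and $-1$ on $w'$. The part $w'\ne0$ is Poisson diffeomorphic to $\{\pi|w|^2>b(y)\}$, which gives the gluing. The part $w'=0$ consists of exceptional spheres of area $b(y)$. The result is a closed $5$-manifold $M$ with a Poisson structure of constant rank $4$.

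Let $x$ be the class of $(e_2/2,0)$, with the adapted chart $z=w-e_2/2$, $y$. We record two properties.
\begin{itemize}
\item[(P1)] There are sphere families at $x$ with areas $y$ and $\lambda y$, on which the leafwise tangent bundle has Chern number zero.
\item[(P2)] There is a time-dependent hamiltonian whose time-one map is given near $x$ by $\Phi(z,y)=(z,\lambda y)$.
\end{itemize}
For (P1), join $e_2/2$ by a path to the exceptional sphere over $je_1$. This gives a family $S_j$ of area $b(\lambda^jy)$, and we take $S_0-S_1$ and $S_1-S_2$. For (P2), the line $e_2/2+\R e_1$ misses all translates of $B$. We translate along it by $e_1$, cutting off the linear hamiltonian near the moving point.

By (P1), the group $N_x$ is dense, so $M$ is not integrable.

\begin{thm}\label{thm:example}
This Poisson manifold has no second order quantization over any set $\Lambda$ accumulating at $0$.
\end{thm}

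The proof is in Paragraph \ref{sub:back}.

\section{Homotopy lifting}

In this section, $x$ is a regular point of a Poisson manifold $M$, not assumed integrable, and $(z,y)$ is an adapted chart at $x$ with $n\geq1$.

\subsection{Lifting to hamiltonians}

\begin{lem}\label{lem:ham}
Let $\sigma_y$ be a sphere family at $x$ with area $a(y)$. There are an integer $m$ and real functions $F,G\in C_c^\infty([0,1]^2\times M)$ such that
\begin{equation}\label{eq:flat}
\partial_sF-\partial_rG+\{F,G\}=0,\qquad F|_{s=0}=F|_{s=1}=0,\qquad G|_{r=0}=0,
\end{equation}
and $G|_{r=1}=-a(y)-\pi m|z_1|^2$ on a neighborhood of $x$ independent of $s$. If the leafwise tangent bundle has Chern number zero on $\sigma_0$, then $m=0$.
\end{lem}

\begin{proof}
Let $\mathcal F$ be the symplectic foliation near the sphere. Choose a leafwise metric that is euclidean in $z$ near $x$. Its exponential maps, corrected by Moser's argument with the radial primitive, give germs of symplectomorphisms $\Psi_w$ from $T_w\mathcal F$ to the leaf of $w$. They depend smoothly on $w$ and are translations for $w$ near $x$.

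Parallel transport in $r$ for a symplectic connection gives symplectic frames $\ell_{r,s,y}:\C^n\to T_{\sigma_y(r,s)}\mathcal F$, equal to the coordinate frame when $r=0$ or $s\in\{0,1\}$. At $r=1$ they form based loops in $Sp(2n,\R)$. The fundamental group of $Sp(2n,\R)$ is generated by the rotation of $z_1$. After correcting the frames by a homotopy, we may thus assume that $\ell_{1,s,y}$ multiplies $z_1$ by $e^{2\pi ims}$ and fixes the other coordinates. Up to sign, $m$ is the Chern number. For small $(z,y)$, put
\[
e_{r,s}(z,y)=\Psi_{\sigma_y(r,s)}(\ell_{r,s,y}z).
\]
On local leaf spaces $e_{r,s}$ induces a holonomy map, so it is a Poisson chart.

The velocities of these charts are leafwise symplectic vector fields. Hence there are unique functions $F_0$ and $G_0$ near $\sigma_0(r,s)$, vanishing at the points $\sigma_y(r,s)$, such that
\[
\partial_r(f\circ e)=\{f,F_0\}\circ e,\qquad\partial_s(f\circ e)=\{f,G_0\}\circ e
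\]
for all $f$. Equality of mixed derivatives shows that $\partial_sF_0-\partial_rG_0+\{F_0,G_0\}$ is a Casimir. At $\sigma_y(r,s)$, differentiating the normalizations gives $\partial_sF_0=-\{F_0,G_0\}$ and $\partial_rG_0=\{F_0,G_0\}$. The Casimir is therefore $-\omega(\partial_r\sigma_y,\partial_s\sigma_y)$. Set
\[
c(r,s,y)=\int_0^r\omega(\partial_r\sigma_y,\partial_s\sigma_y)\,dr,\qquad
\beta(s,y)=\int_0^s\big(c(1,s,y)-a(y)\big)\,ds,
\]
and regard these as Casimirs through $e_{r,s}$. Then $F=F_0+\beta$ and $G=G_0-c+r\,\partial_s\beta$ satisfy \eqref{eq:flat} near $\sigma_0(r,s)$. Since $G_0|_{r=1}=-\pi m|z_1|^2$, the function $G|_{r=1}$ is as stated.

Finally, multiply $F$ by a fixed cutoff function in the chart $e_{r,s}$, and define $G$ on all of $M$ by solving the transport equation \eqref{eq:flat} with $G|_{r=0}=0$. The solution has compact support. By uniqueness along the characteristics $r\mapsto e_{r,s}(z,y)$, it agrees with the previous $G$ for small $(z,y)$.
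\end{proof}

\subsection{Concentrated states}

For the rest of this section, $Q$ is a second order quantization of $M$. Unit vectors $\psi=\psi_\h$ \textbf{concentrate at} $x$ if $Q(f)\psi=f(x)\psi+o(1)$ for all $f$.

By a \textbf{peak function} we mean a function $\nu$ of $|z|^2+|y|^2$, compactly supported in the chart, which is the square of a smooth real function, equals $1-|z|^2-|y|^2$ near $x$, and is less than $1$ away from $x$. If $Q(\nu)\psi=\psi+o(1)$, then $\psi$ concentrates at $x$. Indeed, for each $k$,
\[
\big(Q(f)-f(x)\big)\psi=Q\big((f-f(x))\nu^k\big)\psi+o(1),
\]
and $\sup|(f-f(x))\nu^k|\to0$ as $k\to\infty$.

\begin{lem}\label{lem:ground}
There are unit vectors $\psi$ concentrating at $x$ with the following properties.
\begin{enumerate}
\item If $f$ agrees near $x$ with some $q_j$ or $p_j$, then $Q(f)\psi=O(\h^{1/2})$.
\item If $H$ is real and agrees near $x$ with $a+b|z_1|^2$, for constants $a$ and $b$, then $Q(H)\psi=(a+\h\kappa)\psi+o(\h)$ for a real constant $\kappa$.
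\end{enumerate}
\end{lem}

\begin{proof}
Let $\nu$ be a peak function, and let $\mu=\mu_\h$ be the top of the spectrum of $Q(\nu)$. Since $\nu$ is a square, $Q(\nu)\ge-O(\h)$, and so $\mu\to1$ by \eqref{eq:norm}. Choose a unit vector with $\|(Q(\nu)-\mu)\psi\|\le\h^2$. It concentrates at $x$.

Suppose that $f$ vanishes near $x$. For $\mu$ close to $1$, the functions $f_\mu=f/(\nu-\mu)$ form a compact family, and \eqref{eq:prod} gives
\[
Q(f)\psi=Q(f_\mu)(Q(\nu)-\mu)\psi-\h\,Q\big(C(f_\mu,\nu)\big)\psi+o(\h)=o(\h).
\]
Thus, \emph{modulo $o(\h)$, the vector $Q(f)\psi$ depends only on the germ of $f$ at $x$.} If $\rho=1$ near $x$, it follows that
\begin{equation}\label{eq:one}
Q(\rho)\psi=\mu^{-1}Q(\rho)Q(\nu)\psi+o(\h)=\big(1+\h\,C(\rho,\nu)(x)\big)\psi+o(\h).
\end{equation}

Let $\zeta$ agree with $z_j$ near $x$. There we have $\{\nu,\zeta\}=-2i\zeta$, so \eqref{eq:comm} gives
\[
\big(Q(\nu)-\mu-2\h\big)Q(\zeta)\psi=O(\h^2).
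\]
The number $\mu+2\h$ is at distance $2\h$ from the spectrum, so $Q(\zeta)\psi=O(\h)$. Since $[Q(\zeta),Q(\bar\zeta)]=O(\h)$, we also have $\|Q(\bar\zeta)\psi\|^2=O(\h)$. This proves (1).

If $\zeta'$ has the same germ as $\zeta$, then
\[
Q(\bar\zeta')Q(\zeta)\psi=Q(|\zeta|^2)\psi+\h\,C(\bar\zeta,\zeta)(x)\psi+o(\h).
\]
The left side has norm at most $(\sup|\zeta'|+o(1))\|Q(\zeta)\psi\|$, and $\sup|\zeta'|$ can be made as small as we like. So the right side is $o(\h)$. With \eqref{eq:one}, this proves (2). The constant $\kappa$ is real because $Q(H)$ is self-adjoint.
\end{proof}

\subsection{Lifting to operators}

\begin{prop}[Bohr--Sommerfeld rule]\label{prop:lift}
Take a sphere family at $x$ with area $a(y)$, and let $m$ be as in Lemma \ref{lem:ham}. Let $H\in C_c^\infty(M)$ be real and agree with $a(y)+\pi m|z_1|^2$ near $x$. There is a constant $\theta\in\R$ such that
\[
e^{iQ(H)/\h}\psi=e^{i\theta}\psi+o(1)
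\]
for all $\psi$ concentrating at $x$.
\end{prop}

\begin{proof}
With $F$ and $G$ as in Lemma \ref{lem:ham}, let $K$ solve
\[
\partial_rK=\{F,K\}+D(F,G),\qquad K|_{r=0}=0.
\]
It is real and compactly supported. The operators $\mathbf F=Q(F)/i\h$ and $\mathbf G=Q(G+\h K)/i\h$ are skew-adjoint and smooth in $(r,s)$. By \eqref{eq:comm} and \eqref{eq:flat},
\[
\partial_s\mathbf F-\partial_r\mathbf G+[\mathbf F,\mathbf G]=o(1)
\]
uniformly. Define unitaries by $\partial_rU=\mathbf FU$ and $U|_{r=0}=1$. Then
\[
\partial_r\big(U^{-1}(\partial_sU-\mathbf GU)\big)=U^{-1}\big(\partial_s\mathbf F-\partial_r\mathbf G+[\mathbf F,\mathbf G]\big)U.
\]
From now on we set $r=1$. We have obtained
\begin{equation}\label{eq:loop}
\partial_sU=\mathbf GU+o(1),\qquad U|_{s=0}=U|_{s=1}=1.
\end{equation}

Choose a peak function $\nu$ supported in an open set where $-G=H=a(y)+\pi m|z_1|^2$ for all $s$. Then $\{H,\nu\}=0$, so $[Q(H),Q(\nu)]=O(\h^2)$. It follows that $e^{isQ(H)/\h}\psi$ concentrates at $x$, uniformly in $s\in[0,1]$, and that $\varphi_s=Q(\nu)e^{isQ(H)/\h}\psi$ satisfies
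\[
\varphi_s=e^{isQ(H)/\h}\psi+o(1),\qquad\partial_s\varphi_s=\tfrac i\h Q(H)\varphi_s+O(\h).
\]
The functions $G+H$ and $\nu$ have disjoint supports, so $Q(G+H)Q(\nu)=o(\h)$ by \eqref{eq:prod}. Hence
\[
\mathbf G\varphi_s=\tfrac i\h Q(H)\varphi_s-iK(1,s,x)\varphi_s+o(1).
\]
With \eqref{eq:loop}, this gives $\partial_s(U^{-1}\varphi_s)=iK(1,s,x)U^{-1}\varphi_s+o(1)$. The claim follows with $\theta=\int_0^1K(1,s,x)\,ds$.
\end{proof}

\subsection{Back to the example}\label{sub:back}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Suppose that $Q$ is a second order quantization of the manifold of Section \ref{sec:example}. Let $W$ be a small coordinate box about $x$ on which $\Phi(z,y)=(z,\lambda y)$. Choose real functions $\xi_0,\dots,\xi_4$ agreeing on $W$ with $y,q_1,p_1,q_2,p_2$, and put $T=Q(\xi_0)$.

\emph{Step 1: if $\psi$ concentrates at $x$ and $T\psi=O(\h)$, then $\langle\psi,T\psi\rangle/\h$ has a limit, and this limit is the same for all such $\psi$.} By (P1) and Proposition \ref{prop:lift}, there are $\theta_1,\theta_2$, independent of $\psi$, with
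\[
e^{iT/\h}\psi=e^{i\theta_1}\psi+o(1),\qquad e^{i\lambda T/\h}\psi=e^{i\theta_2}\psi+o(1).
\]
The spectral measures of $T/\h$ in the states $\psi$ have bounded second moments. Each of their weak limit points is a probability measure carried by the set of $\tau$ with $e^{i\tau}=e^{i\theta_1}$ and $e^{i\lambda\tau}=e^{i\theta_2}$. Since $\lambda$ is irrational, this set has at most one element, and the means converge to it.

\emph{Step 2: the holonomy operator.} Let $F_r$ be the hamiltonian in (P2) and $\Phi_r$ its flow. Solve $i\h\,\partial_rV_r=Q(F_r)V_r$ with $V_0=1$. By \eqref{eq:comm}, the derivative of $V_r^{-1}Q(f\circ\Phi\circ\Phi_r^{-1})V_r$ is $O(\h)$. Thus the unitary $V=V_1$ satisfies $Q(f)V=VQ(f\circ\Phi)+O(\h)$.

Take a real $\alpha\in C_c^\infty(W)$ equal to $\pi/2$ near $x$, and put
\[
R=VQ(\sin\alpha),\qquad S=1-Q(1-\cos\alpha).
\]
Then \eqref{eq:prod} gives
\begin{equation}\label{eq:R}
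\begin{gathered}
R^*R+S^2=1+O(\h),\qquad TR=\lambda RT+O(\h),\\
Q(\xi_j)R=RQ(\xi_j)+O(\h)\quad(j\ge1).
\end{gathered}
\end{equation}
Also, $SR=VQ(\cos(\alpha\circ\Phi)\sin\alpha)+O(\h)$. The function here is supported in $W$ and vanishes at $x$, so Hadamard's lemma gives functions $g_j$ with
\begin{equation}\label{eq:SR}
SR=\sum_{j=0}^4VQ(g_j)Q(\xi_j)+O(\h).
\end{equation}

\emph{Step 3: iteration.} Fix a small $y_0>0$. Let $\psi_0$ be given by Lemma \ref{lem:ground} at the point $(0,y_0)$, and put $\psi_k=R^k\psi_0$ for $0\le k\le\h^{-1/4}$. In this range, $\|R^k\|\le2$ for small $\h$. Iterating \eqref{eq:R} gives, uniformly in $k$,
\begin{equation}\label{eq:iter}
Q(\xi_j)\psi_k=O(\h^{1/2})\quad(j\ge1),\qquad
\|(T-\lambda^ky_0)\psi_k\|\le\lambda^k\,o(1)+c_0\h.
\end{equation}
The constant $c_0$ does not depend on $k$, because
\[
TR^k-\lambda^kR^kT=\sum_{l<k}\lambda^lR^l(TR-\lambda RT)R^{k-1-l}.
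\]
We have $S\psi_0=o(1)$. By \eqref{eq:SR} and \eqref{eq:iter},
\begin{equation}\label{eq:loss}
\|S\psi_{k+1}\|\le c_1\lambda^ky_0+O(\h^{1/2}),
\end{equation}
with $c_1$ independent of $y_0$. Now sum the identities $\|\psi_{k+1}\|^2=\|\psi_k\|^2-\|S\psi_k\|^2+O(\h)$. If $y_0$ was chosen small enough, we find that $\|\psi_k\|\ge1/2$ throughout the range, for small $\h$.

Fix $L>0$ and choose $k=k(\h)$ with $L\h\le\lambda^ky_0<L\h/\lambda$. This $k$ is $O(|\log\h|)$, so it lies in our range. Put $\psi=\psi_k/\|\psi_k\|$. By \eqref{eq:iter} and \eqref{eq:loss}, the vectors $S\psi$ and $Q(\xi_j)\psi$ tend to zero. For every $f$, Hadamard's lemma then gives
\[
(Q(f)-f(x))\psi=Q\big((f-f(x))(1-\cos\alpha)\big)\psi+o(1)=o(1).
\]
So $\psi$ concentrates at $x$. By \eqref{eq:iter}, $T\psi=O(\h)$ and $\langle\psi,T\psi\rangle/\h\ge L-2c_0-o(1)$. Since $L$ is arbitrary, this contradicts Step 1.
\end{proof}

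\section{The quantization theorem}

\begin{thm}\label{thm:main}
Let $M$ be an integrable Poisson manifold, and let $\Lambda$ be divisible. Consider the following statements.
\begin{enumerate}
\item[(a)] $M$ has a full quantization over $\Lambda$.
\item[(b)] $M$ has a second order quantization over $\Lambda$.
\item[(c)] $\Sigma(M)$ is prequantizable at every $\h\in\Lambda$.
\item[(d)] $M_\reg$ has a full quantization over $\Lambda$.
\end{enumerate}
Then \textup{(a)} $\Rightarrow$ \textup{(b)} $\Rightarrow$ \textup{(c)} $\Leftrightarrow$ \textup{(d)}. If $M$ is $E$-symplectic, then all four statements are equivalent, and the maps $Q_\h$ in \textup{(a)} can be chosen completely positive.
\end{thm}

We show in Paragraph \ref{sub:nec} that (c) is necessary. In Paragraph \ref{sub:BS} we deduce from (c) that there are enough Bohr--Sommerfeld leaves, and in Paragraph \ref{sub:conv} we construct the operators.

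\subsection{Necessity}\label{sub:nec}

Both (b) and (d) give a second order quantization of $M_\reg$. Let $a\ne0$ be a period of $M$. By Lemma \ref{lem:persist}, we may assume that $a$ is the constant area of a sphere family at a point $x\in M_\reg$. We apply Proposition \ref{prop:lift}, on the manifold $M_\reg$, to the vectors of Lemma \ref{lem:ground}:
\[
e^{i(a/\h+\kappa)}\psi=e^{iQ(H)/\h}\psi+o(1)=e^{i\theta}\psi+o(1).
\]
Hence $e^{ia/\h}$ converges as $\h\to0$ in $\Lambda$. For a fixed $\h_0\in\Lambda$, divisibility shows that the powers $e^{ika/\h_0}$ converge as $k\to\infty$. This forces $e^{ia/\h_0}=1$, which is (c).

\subsection{Bohr--Sommerfeld leaves}\label{sub:BS}

A leaf is \textbf{Bohr--Sommerfeld at} $\h$ if all spheres in it have area in $2\pi\h\Z$. Condition (c) controls only those spheres that lift to the groupoid. Integrability takes care of the others.

\begin{lem}\label{lem:dense}
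Assume \textup{(c)}. Then each nonempty open subset of $M$ meets a Bohr--Sommerfeld leaf for all sufficiently small $\h\in\Lambda$.
\end{lem}

\begin{proof}
Work in an adapted chart inside the open set, and write $N_y\subset\R^d$ for the monodromy group at $(0,y)$. By (M1), we may assume that all nonzero elements of all $N_y$ have length at least $\varepsilon>0$.

Let $y_0$ be a point where the rank $k$ of $N_y$ is maximal. Choose sphere families with areas $b_1,\dots,b_k$ whose differentials at $y_0$ form a basis of $N_{y_0}$. On a neighborhood $Y$ of $y_0$, the $db_i(y)$ are bounded and independent. They generate a subgroup $N'_y\subset N_y$ of the same rank. Its index is bounded on $Y$, because $N_y$ is $\varepsilon$-separated.

Let $y_1\in Y$ be a point where this index is maximal. Choose sphere families with areas $a_1,\dots,a_k$ whose differentials at $y_1$ form a basis of $N_{y_1}$. At $y_1$ we have $db_i=\sum n_{ij}\,da_j$ with integers $n_{ij}$. These relations persist near $y_1$, since the difference of the two sides is a short element of $N_y$. So $N'_y$ already has the maximal index in the group generated by the $da_j(y)$, and this group must be all of $N_y$.

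By (M2), every sphere in the leaf of such a $y$ therefore has area $\sum n_ja_j(y)$ plus a period, for some integers $n_j$. By (c), the leaf is Bohr--Sommerfeld as soon as all $a_j(y)$ lie in $2\pi\h\Z$. The map $(a_1,\dots,a_k)$ is a submersion at $y_1$, so this happens at some $y$ for each small $\h$.
\end{proof}

\subsection{Convolution}\label{sub:conv}

Let $(E,\omega)$ be a symplectic Lie algebroid of rank $2n$ over $M$, integrated by a source $1$-connected Lie groupoid $\mathcal G$. Right translation turns $\omega$ into a symplectic form on each source fibre $P_x$. We call $x$ \textbf{integral at} $\h$ if the periods of this form lie in $2\pi\h\Z$.

\begin{prop}\label{prop:exist}
Suppose that each nonempty open subset of $M$ contains an integral point for all sufficiently small $\h\in\Lambda$. Then $M$ has a full quantization over $\Lambda$ by completely positive maps.
\end{prop}

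This finishes the proof of Theorem \ref{thm:main}. Indeed, if $M$ is $E$-symplectic, then $\mathcal G$ exists by Debord's theorem. Over the dense open set where the anchor is injective, $P_x$ is the universal cover of the symplectic leaf of $x$. There, $x$ is integral exactly when its leaf is Bohr--Sommerfeld, so Lemma \ref{lem:dense} gives (c) $\Rightarrow$ (a). The same argument, applied to the part of $M_\reg$ of each rank and followed by a direct sum, gives (c) $\Rightarrow$ (d).

We now prepare the proof of the proposition. Choose a complex structure on $E$ compatible with $\omega$, so that $\omega(v,w)=\operatorname{Im}(\bar v\cdot w)$ in a unitary frame. The source fibres acquire right-invariant riemannian metrics. We write $\exp_g$ for their exponential maps, identifying the tangent space at $g$ with $E_{\tgt(g)}$. By right invariance, the geometry near $g$ is that of $P_{\tgt(g)}$ near the unit. All local estimates are therefore uniform as long as $\tgt(g)$ stays in a compact subset of $M$.

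For each $\h$, choose a countable dense subset of the set of integral points. For each $x$ in it, choose a hermitian line bundle $L_x\to P_x$ with a connection of curvature $i\omega/\h$, and put $\mathcal H_\h=\bigoplus_xL^2(P_x,L_x)$. A function $f$ on $M$ acts on $\mathcal H_\h$ as multiplication by $f\circ\tgt$.

A \textbf{symbol} is a formal series $a=\sum_{j\ge0}\h^{j/2}a_j$, where $a_j(x,u)$ is smooth on $E$, polynomial in $u\in E_x$, and even or odd in $u$ according to the parity of $j$. Let $\mathcal B$ be the space of symbols. A \textbf{kernel} with symbol $a$ is a family of measurable functions $k_\h$ on $E$ that vanish for $|v|>c\,\h^{1/4}$ and satisfy, for each $N$,
\begin{equation}\label{eq:kernel}
\Big|k_\h(x,v)-e^{-|v|^2/4\h}\sum_{j<N}\h^{j/2}a_j\big(x,v/\sqrt\h\big)\Big|\le c_N\h^{N/2}e^{-|v|^2/c_N\h}.
\end{equation}
Here and below, statements about kernels are made over each compact subset of $M$ and for small $\h$, with positive constants depending on the subset. A kernel determines its symbol. It acts by the twisted convolution
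\[
(k\psi)(g)=(2\pi\h)^{-n}\int_{E_{\tgt(g)}}k_\h(\tgt(g),v)\,\tau_{g,v}\,\psi(\exp_gv)\,dv,
\]
where $\tau_{g,v}$ is parallel transport back to $g$ along the geodesic.

Every symbol has a kernel. To get one, truncate the series at $j=N(\h)$, and restrict to $|v|\le\h^{1/4}$ and to the $N(\h)$-th set of a compact exhaustion of $M$, with $N(\h)\to\infty$ slowly enough. Taking it to be zero for large $\h$, we may arrange that this kernel is a bounded operator for every $\h$. Schur's test gives:
\begin{equation}\label{eq:schur}
\text{a kernel supported over a compact set, with symbol $O(\h^N)$, has norm $O(\h^N)$.}
\end{equation}

\begin{lem}\label{lem:calc}
Kernels are closed under composition, adjoints, and multiplication on either side by smooth functions on $M$. These operations make $\mathcal B$ an associative $*$-algebra over $\C[[\h]]$, on which functions act as multipliers. At each order they are differential in $x$. The leading term of the product is
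\begin{equation}\label{eq:lead}
(a\,\#\,b)(w)=(2\pi)^{-n}\int_{E_x}e^{-|v|^2/2+\bar v\cdot w/2}\,a(v)\,b(w-v)\,dv.
\end{equation}
The leading term of $[a,f]$ is $\h^{1/2}\ell_fa_0$, where the linear function $\ell_f$ on $E$ is $df$ composed with the anchor.
\end{lem}

\begin{proof}
Let $x=\tgt(g)$, $g'=\exp_gv$, and $\exp_gw=\exp_{g'}v'$. Then $x'=\tgt(g')$ and $v'$ are smooth functions of $(x,v,w)$. In a local unitary frame, $v'=w-v+O(|v|^2+|w|^2)$. The holonomy of the small geodesic triangle is $e^{iA/\h}$, where its symplectic area $A$ is a smooth function of $(x,v,w)$ with
\[
A=\tfrac12\omega(v,w)+O(|v|^3+|w|^3).
\]
The composite of $k$ and $k'$ is thus given by
\[
k''_\h(x,w)=(2\pi\h)^{-n}\int k_\h(x,v)\,k'_\h(x',v')\,e^{iA/\h}\,J\,dv,
\]
where the Jacobian $J=|\det\partial v'/\partial w|$ equals $1$ at $v=w=0$.

Insert \eqref{eq:kernel}, rescale $v$ and $w$ by $\sqrt\h$, and apply Taylor's formula in $\sqrt\h$. The exponent becomes
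\[
-\tfrac14|v|^2-\tfrac14|w-v|^2+\tfrac i2\omega(v,w)+O\big(\sqrt\h\,(|v|^3+|w|^3)\big).
\]
On the support, $\sqrt\h(|v|+|w|)=O(\h^{1/4})$, so the last term is a small multiple of $|v|^2+|w|^2$. Hence the remainder of order $N$ is bounded by $\h^{N/2}$ times a Gaussian in $(v,w)$, and so is the error made by dropping the support conditions.

The coefficient of $\h^{j/2}$ in the integrand is $e^{-|w|^2/4}e^{-|v|^2/2+\bar v\cdot w/2}$ times a polynomial in $(v,w)$ with the parity of $j$. This polynomial is bidifferential in the two symbols. For any polynomial $\varphi$, we have
\begin{equation}\label{eq:gauss}
\int e^{-|v|^2/2+\bar v\cdot w/2}\varphi(v,\bar v)\,dv=\int e^{-|v|^2/2}\varphi(v+w,\bar v)\,dv.
\end{equation}
So $k''$ is a kernel, with leading term \eqref{eq:lead}.

The adjoint of $k$ is $\overline{k_\h(x',v')}$ at $w=0$, times a smooth density factor equal to $1$ at $v=0$. Multiplication by $f$ on the left or right multiplies $k_\h(x,v)$ by $f(x)$ or $f(x')$. Taylor's formula treats these cases in the same way.

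None of these formulas involves the line bundles. Associativity and the other algebraic identities can therefore be checked at any $x\in M$ on a small ball about the unit in $P_x$. There a line bundle with the required curvature exists for every $\h$, and the identities hold because they hold for integral operators.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exist}]
Write $\mathbf e$ for the constant polynomial $1$. By \eqref{eq:lead} and \eqref{eq:gauss}, we have $\mathbf e\,\#\,\mathbf e=\mathbf e$. Moreover, $\mathbf e\,\#\,b$ is antiholomorphic and $b\,\#\,\mathbf e$ is holomorphic on each fibre. Thus $\mathbf e\,\#\,b\,\#\,\mathbf e$ is constant on each fibre, for every $b$.

Let $e\in\mathcal B$ be the self-adjoint part of $\mathbf e$. Its leading term is $\mathbf e$. The usual formula for lifting idempotents (see \cite{Fe}),
\[
\Pi=\tfrac12+\big(e-\tfrac12\big)\big(1+4(e^2-e)\big)^{-1/2},
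\]
computed after adjoining a unit, gives a self-adjoint idempotent $\Pi\in\mathcal B$ with the same leading term. For $f\in C^\infty(M,\C)[[\h]]$, put $\mathcal T(f)=\Pi f\Pi$.

We claim that $\mathcal T$ is a bijection onto $\Pi\mathcal B\Pi$. If $b=\Pi b\Pi$ has leading term $\h^{j/2}b_j$, then $b_j=\mathbf e\,\#\,b_j\,\#\,\mathbf e$ is a function on $M$, and so $j$ is even. Subtracting $\mathcal T(\h^{j/2}b_j)$ and repeating proves surjectivity. The map $f\mapsto\mathcal T(f)|_{u=0}$ is a power series in $\h$ of differential operators, starting with the identity. This proves injectivity, and it shows that the associative product defined by
\[
\mathcal T(f)\mathcal T(g)=\mathcal T(f\star g),\qquad f\star g=\sum\h^jC_j(f,g),
\]
is bidifferential. Its unit is $1$. The identity
\[
\mathcal T(f)\mathcal T(g)-\mathcal T(fg)=\Pi\,[\Pi,f]\,[\Pi,g]\,\Pi
\]
gives $C_0(f,g)=fg$ and $C_1(f,g)=\mathbf e\,\#\,\ell_f\,\#\,\ell_g\,\#\,\mathbf e$. For real $f$ and $g$, write $\ell_f=\alpha\cdot u+\bar\alpha\cdot\bar u$ and $\ell_g=\beta\cdot u+\bar\beta\cdot\bar u$. By \eqref{eq:gauss},
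\[
C_1(f,g)=(\bar\alpha\cdot\bar u)\,\#\,(\beta\cdot u)=-2\,\bar\alpha\cdot\beta.
\]
Hence $C_1(f,g)-C_1(g,f)=-4i\operatorname{Im}(\bar\alpha\cdot\beta)=i\{f,g\}$, and $\star$ is a star product on $M$.

Let $\Pi_\h$ be a bounded operator given by a kernel with symbol $\Pi$, as constructed above, and define
\[
Q_\h(f)=\Pi_\h^*\,f\,\Pi_\h.
\]
These maps are continuous and completely positive. The kernel of $Q(f)$ is supported over a compact set and has symbol $\mathcal T(f)$. So \eqref{eq:full} follows from Lemma \ref{lem:calc} and \eqref{eq:schur}.

It remains to prove that the norms converge. Let $|f|_Q=\limsup\|Q(f)\|$. Schur's test gives $|f|_Q\le2^n\sup|f|$, and \eqref{eq:full} gives $|\bar ff|_Q=|f|_Q^2$. Applying the first bound to $(\bar ff)^{2^j}$ and letting $j\to\infty$, we get $|f|_Q\le\sup|f|$.

For the opposite inequality, let $x$ be one of the chosen integral points. Let $\psi_x\in\mathcal H_\h$ represent the functional that evaluates $\Pi_\h\psi$ at the unit of $P_x$. Evaluating the kernels of $\Pi_\h\Pi_\h^*$ and $\Pi_\h Q(f)\Pi_\h^*$ at $(x,0)$ gives
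\[
(2\pi\h)^n\|\psi_x\|^2=1+o(1),\qquad(2\pi\h)^n\langle\psi_x,Q(f)\psi_x\rangle=f(x)+o(1),
\]
uniformly for $x$ in compact sets. For small $\h$, the open set where $|f|>\sup|f|-\varepsilon$ contains such a point $x$. Therefore $\liminf\|Q(f)\|\ge\sup|f|$.
\end{proof}

\section{Symplectic manifolds and complete Poisson maps}

The source fibres of the groupoid of a symplectic manifold are universal covers, so its periods are the areas of spheres. Theorem \ref{thm:main} thus settles the symplectic case, compact or not.

\begin{cor}\label{cor:symp}
A symplectic manifold $(M,\omega)$ has a second order quantization over $(0,1]$ if and only if $\omega$ vanishes on $\pi_2(M)$. It has one over $\{1/k\}$ if and only if $\omega(\pi_2(M))\subset2\pi\Z$. In each case, it then has a full quantization over the same set.
\end{cor}

\begin{example}
A log symplectic manifold is integrable by Debord's theorem. By Lemma \ref{lem:persist}, its periods are the areas of spheres in its open leaves. So it has a full quantization over $(0,1]$ exactly when these areas vanish. This includes every connected log symplectic surface with nonempty degeneracy locus.
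\end{example}

\begin{example}
Proposition \ref{prop:exist} applies directly to any regular Poisson manifold whose leaves have $\pi_2=0$, such as the Reeb foliation of $S^3$ with a leafwise area form. It also applies to the Poisson structure induced by any action of a Lie group with a right-invariant symplectic form. There $E$ is the action algebroid, and the $P_x$ are $1$-connected Lie groups, which have $\pi_2=0$.
\end{example}

Finally, we combine our theorem with the integration of Poisson maps. By \cite{CDW} (see also \cite{Za}), a complete Poisson map $\phi:X\to Y$ between integrable Poisson manifolds integrates to a symplectic comorphism. This consists of smooth maps $\Phi_x$, from the source fibre of $\Sigma(Y)$ over $\phi(x)$ to that of $\Sigma(X)$ over $x$, whose graphs together form a lagrangian submanifold of $\overline{\Sigma(X)}\times\Sigma(Y)$. It follows that quantizability descends along complete maps.

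\begin{cor}
Let $\phi:X\to Y$ be a complete Poisson map with dense image between integrable Poisson manifolds, and let $\Lambda$ be divisible. If $X$ has a second order quantization over $\Lambda$, then $Y_\reg$ has a full quantization over $\Lambda$. If $Y$ is $E$-symplectic, then so does $Y$.
\end{cor}

\begin{proof}
The graph of $\Phi_x$ is isotropic, so $\Phi_x$ preserves the areas of spheres. Each period of $Y$ at $\phi(x)$ is therefore a period of $X$. By Lemma \ref{lem:persist} and density, these are all the periods of $Y$. Now apply Theorem \ref{thm:main}, first to $X$ and then to $Y$.
\end{proof}

Completeness cannot be dropped. The complement of a point in the symplectic two-sphere is dense, and by Corollary \ref{cor:symp} it can be quantized over $(0,1]$, while the sphere cannot.

\end{document}
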